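\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\cO{\mathcal O}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cS{\mathcal S}
\def\fc{\mathfrak c}\def\fn{\mathfrak n}\def\ft{\mathfrak t}\def\fp{\mathfrak p}\def\fm{\mathfrak m}
\def\rb{\bar\rho}
\def\GL{\mathrm{GL}}\def\PGL{\mathrm{PGL}}\def\Gal{\mathrm{Gal}}\def\Fr{\mathrm{Fr}}
\def\ad{\mathrm{ad}}\def\ur{\mathrm{ur}}\def\Nm{\mathrm{Nm}}\def\Sel{\mathrm{Sel}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\length}{length}\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

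\title[Deformation rings for arbitrary irreducible image]{Deformation rings and Hecke algebras for arbitrary irreducible residual image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study minimal deformation rings of two-dimensional mod $\ell$ Galois representations over totally real fields, for $\ell$ odd, assuming nothing about the image beyond absolute irreducibility. The homology of the quaternionic modular orbifold is shown to be free of rank one over the deformation ring. The ring is a Hecke algebra and a complete intersection if the representation is not induced from $F(\zeta_\ell)$. In the remaining case we compute its torsion, its failure of self-duality, and the higher homology of the orbifold.
\end{abstract}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $F$ be a totally real field and $\ell$ an odd prime. The Langlands correspondence predicts which two-dimensional $\ell$-adic representations of $G_F$ arise from Hilbert modular forms, and Mazur's deformation theory gives this prediction an integral form. Let $\cO$ be the ring of integers of an $\ell$-adic field $E$, with residue field $k$, and fix an absolutely irreducible representation
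$$\rb:G_F\longrightarrow\GL_2(k).$$
The lifts of $\rb$ of a given local type $\cD$ are parametrized by a ring $R_\cD$, and the modular ones by a Hecke algebra $T_\cD$.

Wiles and Taylor \cite{W}, \cite{TW} proved over $\Q$ that these rings coincide and are complete intersections. Fujiwara \cite{Fu} extended this to totally real fields. He showed at the same time that the cohomology of the relevant quaternionic variety is free over $R_\cD$ (see also Diamond \cite{D}). Write $\omega$ for the mod $\ell$ cyclotomic character. Fujiwara's theorem requires the following condition.
\begin{itemize}
\item[(TW)] The restriction of $\rb$ to $G_{F(\zeta_\ell)}$ is absolutely irreducible. Moreover, we are not in the case where $\ell=5$, the projective image is $\PGL_2(\F_5)$, and $\omega$ is its quadratic character.
\end{itemize}

For the modularity of individual lifts, (TW) has since been weakened by Skinner--Wiles \cite{SW}, Thorne \cite{Th1} and Khare--Thorne \cite{KT}; see \cite{Th2}, \cite{DoT} for recent work on residual hypotheses. As far as we know, these results concern the points of $R_\cD$ in characteristic zero, and do not identify the ring.

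\begin{quest}
What is the relation between $R_\cD$, $T_\cD$ and the cohomology when {\rm(TW)} fails?
\end{quest}

We answer this for minimal types and every absolutely irreducible $\rb$. One class behaves differently from all the others. Call $\rb$ \emph{exceptional} if $\rb\simeq\rb\otimes\omega$, that is, if $K=F(\zeta_\ell)$ is quadratic over $F$ and $\rb$ is induced from $G_K$. Serre's counterexample to the first form of his conjecture on the nebentypus belongs to this class \cite{Ri2}.

A type $\cD$ determines a quaternionic modular orbifold of dimension $j=0$ or $1$, with a local system on it. Let $M_{\cD,n}$ be the part of its homology in degree $j+n$ which belongs to $\rb$ and $\cD$; when $j=1$ we take the invariants of a complex conjugation. Put $M_\cD=M_{\cD,0}$, and let $T_\cD$ be the Hecke algebra of $M_\cD\otimes E$. The definitions are in \S\ref{sec-mod}. The main result is the following.

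\begin{thm}[Freeness and $R=T$]\label{thmA}
Let $\ell$ be odd, let $\rb$ be absolutely irreducible, and let $\cD$ be a deformation type in the sense of \S\ref{ss-local} with $M_\cD\ne0$. Then $M_\cD$ is free of rank one over $R_\cD$, and $T_\cD$ is the quotient of $R_\cD$ by its $\cO$-torsion.

If $\rb$ is not exceptional, then $R_\cD\simeq T_\cD$, and this ring is a complete intersection.
\end{thm}

In the exceptional case the discrepancy can be computed exactly. Let $w$ be the number of $\ell$-power roots of unity in $K$, and put
$$C_\cD=R_\cD/\bigl(w,\ \tr\rho^{\mathrm{univ}}(g)\ \ (g\notin G_K)\bigr).$$
This non-zero ring is the dihedral locus of $R_\cD$, reduced modulo $w$.

\begin{thm}[The exceptional case]\label{thmB}
In Theorem \ref{thmA}, suppose that $\rb$ is exceptional. There is an exact sequence of $R_\cD$-modules
$$0\longrightarrow C_0\longrightarrow R_\cD\longrightarrow\Hom_\cO(R_\cD,\cO)\longrightarrow C_1\longrightarrow0$$
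with the following properties.
\begin{enumerate}
\item One of $C_0$, $C_1$ is isomorphic to $C_\cD$, and the other is zero.
\item For every $n\geq1$, $M_{\cD,n}\simeq C_{n\bmod2}$.
\item In parallel weight two, $C_0=0$ if $j=0$, and $C_1=0$ if $j=1$.
\end{enumerate}
\end{thm}

Thus there are two possibilities. Either $R_\cD=T_\cD$, and the dualizing module is an extension of $C_\cD$ by $R_\cD$. Or $R_\cD\to T_\cD$ has kernel $C_\cD$, and $T_\cD$ is Gorenstein if it is non-zero. Both occur (Remark \ref{rem-example}).

The adjoint Selmer group is also determined. Let $\rho$ be an $\cO$-valued lift of type $\cD$, and let $\eta_\rho$ be its cohomological congruence ideal (\S\ref{ss-selmer}). It is a fractional ideal, since the points of an orbifold have fractional mass.

\begin{cor}\label{corC}
Under the assumptions of Theorem \ref{thmA},
$$\length\Sel_\cD(F,\ad^0\rho\otimes E/\cO)=\ord\eta_\rho+\length H^0(F,\ad^0\rho(1)\otimes E/\cO).$$
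\end{cor}

The last term is the torsion factor in the Bloch--Kato conjecture \cite{BK}. It is non-zero precisely in the exceptional case.

We comment on the assumptions. The determinant is fixed. Away from $\ell$ our types are minimal, or Steinberg at places where the residual Frobenius is not scalar. Above $\ell$ they are nearly ordinary or flat. The condition $M_\cD\neq0$ holds whenever $\rb$ has a modular lift of type $\cD$. We do not prove residual modularity, and we do not treat $\ell=2$. Nor do we treat unrestricted ramification away from $\ell$, which \cite{Fu} does under (TW).

The proof has two steps. In the first, we add Steinberg conditions at a set $Q$ of auxiliary places, until the rest of the dual Selmer group can be removed by Taylor--Wiles places. Patching then proves the theorem for the new type $\cD_Q$. Such places were introduced by Ramakrishna \cite{Ram2}. They were combined with patching in \cite{Th1}, for $\rb$ induced from a totally real field, and in \cite{KT} for $\ell=5$. For $\rb$ induced from a CM field we have to shrink a Selmer group together with its dual, so the original deformations need not be approximated by deformations of type $\cD_Q$.

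In the second step we remove the places of $Q$ one at a time. At Iwahori level, the Steinberg and unramified loci are defined by two elements $a$ and $x$ with $ax=0$. The description of monodromy used by Ribet \cite{Ri1} shows that the kernel of $a$ on cohomology is the image of $x$. An elementary lemma then carries freeness from the locus $a=0$ to the locus $x=0$. No form of Ihara's lemma is assumed. The plan of descending from a new quotient to the minimal level is due to Khare \cite{Kh}, who carried it out over $\Q$ for large image using the numerical criterion. In the exceptional case each removal shifts a Tate homology group by one degree, and this gives Theorem \ref{thmB}.

The commutative algebra is in \S\ref{sec-alg}. Deformation rings are defined in \S\ref{sec-gal} and Hecke modules in \S\ref{sec-mod}. In \S\ref{sec-mono} we study the addition and removal of a Steinberg place, and in \S\ref{sec-cheb} we choose $Q$. Theorem \ref{thmA} is proved in \S\ref{sec-main}, and the other two results in \S\ref{sec-exc}.

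\section{Conventions}

For a finite place $v$ of $F$, we write $q_v$ for the order of the residue field $k(v)$, and $\Fr_v$ for a geometric Frobenius element. The maximal $\ell$-quotient of $k(v)^\times$ is $\Delta_v$. We fix a real place $\iota_0$ and a complex conjugation $c\in G_F$.

The field $E$ has uniformizer $\varpi$. It is assumed large enough to contain the $\ell$-th roots of unity and to define the coefficient systems below, and $k$ is assumed to contain all eigenvalues of $\rb$. For an element $a$ acting on a module $N$, its kernel is $N[a]$. A submodule is \emph{saturated} if the quotient has no $\cO$-torsion.

Let $\pi$ be a cuspidal representation of $\GL_2$ over $F$ of discrete infinity type. We normalize $\rho_\pi$ as in \cite{Fu}, so that $\Fr_v$ has characteristic polynomial $X^2-T_vX+q_vS_v$ at a spherical place $v\nmid\ell$. Since $\pi_v$ is generic, the ratio of the two roots is not $q_v^{\pm1}$. The correspondence $\pi\mapsto\rho_\pi$ is compatible with the local correspondence at all finite places \cite{Car2}, \cite{T}, \cite{Sk}.

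We write $\ad$ for the trace zero endomorphisms of $\rb$, which form a self-dual module, and $h^i$ for $\dim_kH^i$. Then $h^0(F,\ad(1))$ is $1$ if $\rb$ is exceptional and $0$ otherwise.

Suppose that $\rb$ becomes reducible over $F(\zeta_\ell)$. By Clifford theory $\rb=\Ind_{G_K}^{G_F}\psi$, where $K$ is the quadratic extension of $F$ inside $F(\zeta_\ell)$. The character $\psi$ and its conjugate $\psi'$ are distinct on $G_{F(\zeta_\ell)}$, because the projective image is not cyclic. The image of $\rb$ has order prime to $\ell$, and there is an orthogonal decomposition
\begin{equation}\label{eq-dec}
\ad=\fc\oplus W,\qquad W=\Ind_{G_K}^{G_F}(\psi/\psi'),
\end{equation}
where $\fc$ is the line of diagonal matrices in the induced basis. We call this the \emph{dihedral case}. The field $K$ is either totally real or CM.

\section{Two criteria for freeness}\label{sec-alg}

\subsection{Taylor--Wiles systems}

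\begin{prop}\label{prop-patch}
Let $R$ be a complete noetherian local $\cO$-algebra, $\delta\in R$ an element with $\delta^w=1$ for some $w\geq1$, and $M\neq0$ an $R$-module. Let $r\geq1$. Suppose that for every $n\geq1$ we are given:
\begin{itemize}
\item a product $\Delta_n$ of $r$ cyclic $\ell$-groups of order at least $\ell^n$;
\item a complete local $\cO[\Delta_n]$-algebra $R_n$, topologically generated over $\cO$ by $r$ elements, and $\delta_n\in R_n$ with $\delta_n^w=1$;
\item an $R_n$-module $M_n$ which is finite free over $\cO[\Delta_n]$;
\item an identification of $(R_n,\delta_n,M_n)\otimes_{\cO[\Delta_n]}\cO$ with $(R,\delta,M)$.
\end{itemize}
Then $M$ is free over $R$, and $\delta\in\cO$.
\end{prop}

\begin{proof}
Freeness is the criterion of Diamond \cite{D} and Fujiwara \cite[\S2.2]{Fu}. In their construction, include the image of $\delta_n$ among the finite data to be patched. We obtain a quotient $R_\infty$ of $\cO[[X_1,\dots,X_r]]$ which surjects onto $R$, a lift $\delta_\infty\in R_\infty$ of $\delta$ with $\delta_\infty^w=1$, and a non-zero finite $R_\infty$-module of depth $r+1$. Hence $R_\infty=\cO[[X_1,\dots,X_r]]$. The roots of unity in this ring lie in $\cO$.
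\end{proof}

\subsection{Passing from one branch to the other}

In the next lemma $(a,x)$ turns out to be a pair of exact zero divisors in the sense of Henriques and \c{S}ega \cite{HS}.

\begin{lem}\label{lem-node}
Let $A$ be a complete noetherian local $\cO$-algebra, and let $a,x$ be elements of its maximal ideal with $ax=0$. Let $N$ be an $A$-module which is finite free over $\cO$. Assume that:
\begin{enumerate}
\item $N[a]=xN$;
\item $xN$ is free of rank one over $A/aA$;
\item $N\otimes E$ is a cyclic $A\otimes E$-module.
\end{enumerate}
Then $N$ is free of rank one over $A$, and $A[a]=xA$, $A[x]=aA$.
\end{lem}

\begin{proof}
Choose $e\in N$ such that $xe$ generates $xN$. Let $J$ be the kernel of the map $f:A\to N$, $b\mapsto be$. If $b\in J$, then $b$ kills $xe$, so $b=au$ for some $u$ by (2). Then $ue\in N[a]=Axe$, so $u\in xA+J$ and $b\in aJ$. Nakayama's lemma gives $J=0$. In particular $A$ is finite free over $\cO$.

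Now (1) gives $A[a]=xA$, and (2) gives $A[x]=aA$. The periodic complex with differentials $a$ and $x$ is thus an exact complex of free $\cO$-modules. It stays exact modulo $\varpi$, so $\bar A[a]=x\bar A$ for $\bar A=A/\varpi$.

The map $f$ identifies $xA$ with the saturated submodule $N[a]$. Therefore $f\bmod\varpi$ is injective on $\bar A[a]$. As $a$ is nilpotent in $\bar A$, it is injective on $\bar A$. By (3) the $\cO$-rank of $N$ is at most that of $A$, so $f$ is bijective.
\end{proof}

\section{Galois deformations}\label{sec-gal}

From now on $\rb$ is absolutely irreducible and totally odd. Oddness is implied by $M_\cD\neq0$.

\subsection{Local conditions}\label{ss-local}

Fix a discrete infinity type. Let $\chi$ be the lift of $\det\rb$ which is the product of the corresponding power of the cyclotomic character and a character of order prime to $\ell$. All lifts are required to have determinant $\chi$.

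\begin{dfn}
A \emph{deformation type} $\cD$ consists of a finite set $\Sigma$ of finite places, containing those above $\ell$ and those where $\rb$ ramifies, and one of the following conditions at each $v\in\Sigma$.
\begin{itemize}
\item[\bf f] $v\nmid\ell$, and the lift is minimally ramified (``finite'' in \cite[\S3.2]{Fu}).
\item[\bf st] $v\nmid\ell$, $\rb$ is unramified at $v$, and $\rb(\Fr_v)$ is non-scalar with eigenvalues $\bar\alpha$, $q_v\bar\alpha$. The lift has an unramified stable line on which $\Fr_v$ acts by the square root of $\chi(\Fr_v)/q_v$ lifting $\bar\alpha$.
\item[\bf n.o.] $v\mid\ell$, and $\rb|_{G_{F_v}}$ has a subcharacter $\bar\chi_1$ and quotient $\bar\chi_2$ with $\bar\chi_1/\bar\chi_2\neq1,\omega$. The lift has a subcharacter lifting $\bar\chi_1$, with prescribed restriction to inertia.
\item[\bf n.o.f.] $v\mid\ell$, and the weight at $v$ is two. The condition is as in {\bf n.o.}, except that we only assume $\bar\chi_1\neq\bar\chi_2$, and require $\rb$ and its lift to be finite flat after a prescribed twist.
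\item[\bf fl] $v\mid\ell$, $F_v$ is absolutely unramified, and the weight at $v$ is two. Both $\rb$ and its lift are finite flat after a prescribed twist.
\end{itemize}
The prescribed characters are determined by $\rb$ and the infinity type as in \cite[\S7.2]{Fu}. In {\bf st} we call $\bar\alpha$ the \emph{sign}. There are two possible signs if $q_v\equiv-1\bmod\ell$, and one otherwise.
\end{dfn}

Let $L_v\subset H^1(F_v,\ad)$ be the tangent space of the condition at $v$. Each condition is represented by a formally smooth quotient of the local lifting ring, and
\begin{equation}\label{eq-loc}
\dim L_v-h^0(F_v,\ad)=\begin{cases}[F_v:\Q_\ell]&(v\mid\ell),\\0&(v\nmid\ell).\end{cases}
\end{equation}
For all conditions but {\bf st}, see \cite[\S\S3.3, 3.6]{Fu}, \cite[\S2.4]{CHT}, \cite[\S3.2]{KW} and \cite{Ram1}. For {\bf st}, the stable line is determined by the lift, since $\rb(\Fr_v)$ is non-scalar. There are three free parameters: the line, and the upper right entries of a Frobenius lift and of a generator of tame inertia. This gives smoothness and \eqref{eq-loc}, and shows that $L_v$ is spanned by a ramified class.

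\begin{lem}\label{lem-trans}
In the dihedral case, $\dim\bigl(L_v\cap H^1(F_v,\fc)\bigr)\leq h^0(F_v,\fc)$ for all $v\in\Sigma$.
\end{lem}

\begin{proof}
For {\bf f}, $L_v$ is the unramified subspace, and equality holds.

For {\bf st}, {\bf n.o.} and {\bf n.o.f.}, the representation $\rb|_{G_{F_v}}$ is a sum of two distinct characters. Write $\ad=\ft\oplus\fn\oplus\fn^-$ accordingly. Then $L_v\subset H^1_\ur(F_v,\ft)\oplus H^1(F_v,\fn)$. If $\fc$ projects non-trivially to $\fn^-$, the intersection is zero. Otherwise $\fc$ is a stable line in $\ft\oplus\fn$ which is not isotropic. Hence $\fc=\ft$, and the intersection consists of unramified classes.

We reduce {\bf fl} to the previous case. Here $K/F$ is ramified at $v$, so the two tame characters of $\rb$ have ratio $\omega^{(\ell-1)/2}$. By Raynaud's theorem \cite{Ray} they are, up to a common twist, products of fundamental characters of some level $f$, with exponents $e_i,e_i'\in\{0,1\}$. Thus
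$$\sum_{i=0}^{f-1}\Bigl(e_i-e_i'+\frac{\ell-1}2\Bigr)\ell^i\equiv0\pmod{\ell^f-1}.$$
The digits lie in $[0,\ell-1]$, so all of them are $0$ or all are $\ell-1$. This forces $\ell=3$, with one character \'etale and the other multiplicative. By the connected-\'etale sequence, the flat lifts then satisfy {\bf n.o.f.}
\end{proof}

\subsection{Global deformation rings}\label{ss-global}

A \emph{Taylor--Wiles place} is a place $v\notin\Sigma$ with $q_v\equiv1\bmod\ell$ at which $\rb(\Fr_v)$ has distinct eigenvalues. We choose one of them, $\bar\alpha_v$.

For a finite set $P$ of such places, let $R_\cD^P$ represent the deformations which satisfy $\cD$ at $\Sigma$ and are unramified outside $\Sigma\cup P$. Put $R_\cD=R_\cD^\emptyset$. At $v\in P$ every deformation is a sum of two characters \cite[Appendix]{TW}. The restriction to inertia of the one lifting $\bar\alpha_v$ makes $R_\cD^P$ an algebra over $\cO[\Delta_P]$, where $\Delta_P=\prod_{v\in P}\Delta_v$. We have $R_\cD^P\otimes_{\cO[\Delta_P]}\cO=R_\cD$.

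Let $H^1_{\cD,P}$ be the tangent space of $R_\cD^P$, and $H^{1,\perp}_{\cD,P}\subset H^1(F,\ad(1))$ the dual Selmer group. By \eqref{eq-loc} and the Greenberg--Wiles formula,
\begin{equation}\label{eq-GW}
\dim H^1_{\cD,P}-\dim H^{1,\perp}_{\cD,P}=\#P-h^0(F,\ad(1)).
\end{equation}

If $\rb$ is not exceptional, put $P_0=\emptyset$. If it is exceptional, fix a Taylor--Wiles place $y$ with $\#\Delta_y=w$, and put $P_0=\{y\}$. Such a place exists, because $K(\zeta_{\ell w})/K$ has degree $\ell$ while $\psi/\psi'$ has order prime to $\ell$. Let $\delta$ be a generator of $\Delta_{P_0}$.

\begin{lem}\label{lem-pres}
$R_\cD^{P_0}\simeq\cO[[X_1,\dots,X_g]]/(f_1,\dots,f_g)$ for some $g\geq0$.
\end{lem}

\begin{proof}
By \eqref{eq-GW}, it suffices to bound the number of relations by $\dim H^{1,\perp}_{\cD,P_0}$. The usual obstruction argument \cite[\S2.2]{CHT} gives this bound, provided that a global deformation can be lifted locally at each place through any small extension. At $\Sigma$ this follows from smoothness.

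It remains to consider $y$ in the exceptional case. The global obstruction class in $H^2$ vanishes locally away from $y$. By global reciprocity, its component at $y$ annihilates the image of $H^0(F,\ad(1))$ in $H^0(F_y,\ad(1))$. Both spaces have dimension one, so this component vanishes too.
\end{proof}

\subsection{The ring at Iwahori level}\label{ss-iw}

Let $v\notin\Sigma\cup P_0$ be a place where {\bf st} is defined, and choose a sign $\bar\alpha$. Let $\cD_v$ be the type obtained by adding this condition. For a set $Q$ of such places with signs, we define $\cD_Q$ in the same way. Fix a lift $\phi$ of $\Fr_v$, and an element $\tau$ of inertia at $v$ which generates its maximal pro-$\ell$ quotient.

Let $A$ represent the pairs $(\rho,\alpha)$ of the following kind. The deformation $\rho$ satisfies the conditions of $R_\cD^{P_0}$ away from $v$. The element $\alpha$ lifts $\bar\alpha$, and with $\beta=\chi(\phi)/\alpha$ we have
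$$\tr\rho(\phi)=\alpha+\beta,\qquad(\rho(\tau)-1)(\rho(\phi)-\beta)=0=(\rho(\phi)-\alpha)(\rho(\tau)-1).$$
Since $\rb(\phi)$ is non-scalar, $\Lambda=\operatorname{im}(\rho(\phi)-\beta)=\ker(\rho(\phi)-\alpha)$ is a direct summand of rank one. In a basis adapted to $\Lambda$,
$$\rho(\phi)=\begin{pmatrix}\alpha&*\\0&\beta\end{pmatrix},\qquad\rho(\tau)=\begin{pmatrix}1&x\\0&1\end{pmatrix}.$$
Put $a=q_v\alpha-\beta$. The tame relation says that $ax=0$. We have
\begin{equation}\label{eq-branches}
A/aA=R_{\cD_v}^{P_0},\qquad A/xA=\Bigl(R_\cD^{P_0}[\alpha]/\bigl(\alpha^2-\alpha\tr\rho(\phi)+\chi(\phi)\bigr)\Bigr)_{\bar\alpha},
\end{equation}
where the subscript denotes the local factor at $\bar\alpha$. The second ring is free over $R_\cD^{P_0}$, of rank one if $q_v\not\equiv1\bmod\ell$ and of rank two otherwise.

\section{Modular varieties and Hecke modules}\label{sec-mod}

\subsection{The module attached to a type}\label{ss-module}

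To each condition other than {\bf st}, \cite[\S\S3.7, 6.3]{Fu} attaches a local quaternion algebra $D_v$, a compact open subgroup $U_v\subset D_v^\times$, and a character $\nu_v$ of $U_v$ of order prime to $\ell$. For {\bf st} we take the division algebra, the units of its maximal order, and $\nu_v=1$. Outside $\Sigma$ we take $\GL_2(o_{F_v})$ and $\nu_v=1$.

Let $D$ be the quaternion algebra with these finite components which is ramified at all real places other than $\iota_0$. Put $j=1$ if $D$ splits at $\iota_0$, and $j=0$ otherwise. As in \cite{Fu}, we assume throughout that $D\neq M_2(\Q)$.

Put $U=\prod U_v$ and $Z=\mathbb A_{F,f}^\times$. Extend $\nu=\prod\nu_v$ to $UZ$ by the central character corresponding to $\chi$. Choose an open normal subgroup $U'$ of $U$ which equals $\ker\nu_v$ at the places $v$ under consideration and is sufficiently small elsewhere. Let $X_{U'}$ be the associated Shimura curve or finite set, and $\cF$ the lisse $\cO$-sheaf of the given infinity type \cite[\S4.2]{Fu}. By \emph{parallel weight two} we mean that $\cF$ is constant.

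The finite group $G=UZ/U'F^\times$ acts on $\Hom_\cO(\nu,H^j(X_{U'},\cF))$. Let $H(U')$ be the direct summand cut out by the following:
\begin{itemize}
\item the maximal ideal $\fm$ attached to $\rb$ in the algebra of the operators $T_v$;
\item at each place of type {\bf n.o.} or {\bf n.o.f.}, the unit residual eigenvalue of the normalized Hecke operator which corresponds to $\bar\chi_1$;
\item at each place of type {\bf st}, the residual eigenvalue of a uniformizer of $D_v$ which corresponds to the sign.
\end{itemize}
Since $\rb$ is absolutely irreducible, the cohomology of $\cF/\varpi$ localized at $\fm$ is concentrated in degree $j$ \cite[\S5.2]{Fu}. In particular $H(U')$ is $\cO$-free. A superscript $+$ denotes the invariants of $c$ if $j=1$, and has no effect if $j=0$.

\begin{dfn}
We put $M_{\cD,n}=H_n(G,H(U')^+)$ and $M_\cD=M_{\cD,0}$. We let $T_\cD$ be the $\cO$-algebra generated by the operators $T_v$ on $M_\cD\otimes E$.
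\end{dfn}

By Poincar\'e duality and the Hochschild--Serre spectral sequence, $M_{\cD,n}$ is a direct summand of the homology of the orbifold $[X_{U'}/G]$ in degree $j+n$. It does not depend on $U'$.

We use two standard properties of these types. A cuspidal representation $\pi$ contributes at most a line to $M_\cD\otimes\bar E$. If it contributes, then $\rho_\pi$ is of type $\cD$. Both are checked place by place; see \cite[\S\S3.7, 6.3, 7]{Fu}. The local monodromy hypothesis made there follows from local-global compatibility at $\ell$ and weak admissibility.

\subsection{Projectivity}

Let $v\nmid\ell$ be a place where $D$ splits, and let $U_0(v)$ be the Iwahori subgroup at $v$. The ratio of the diagonal entries defines a map $U_0(v)\to\Delta_v$, whose kernel we denote by $U_1(v)$. Thus $U_1(v)=U_0(v)$ if $q_v\not\equiv1\bmod\ell$.

In the next lemma $U$ may be any level, and $\nu$ any smooth type of finite rank.

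\begin{lem}\label{lem-proj}
Suppose that $\rb$ is not exceptional, or that $U_v\subset U_1(v)$ for some $v$. Then $H(U')$ is a projective $\cO[G]$-module.
\end{lem}

\begin{proof}
Suppose first that $U_v\subset U_1(v)$. The stabilizer in $G$ of a point of $X_{U'}$ is isomorphic to a finite subgroup of $D^\times/F^\times$ which is conjugate into $UZ/F^\times$. For an element of order $\ell$, the ratio of the two eigenvalues would be a primitive $\ell$-th root of unity, and would still have order $\ell$ modulo $v$. This is impossible in $U_1(v)F_v^\times$.

So a Sylow $\ell$-subgroup of $G$ acts freely, and the cohomology complex is perfect over its group ring. After localization at $\fm$, its mod $\varpi$ cohomology lies in one degree. Hence $H(U')$ is free over that group ring \cite[\S8.4]{Fu}, and is projective over $\cO[G]$.

If $\rb$ is not exceptional, there is a $g\in G_F$ with $\omega(g)\neq1$ and $\tr\rb(g)\neq0$. So there is a place $v$, prime to $\ell$ and to the level $U'$, with $q_v\not\equiv1\bmod\ell$ and $T_v\notin\fm$. The automorphism $T_v$ of $H(U')$ factors $G$-equivariantly through $H(U'\cap U_0(v))$, which is projective by the first case.
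\end{proof}

\subsection{Taylor--Wiles places}

For $P\supset P_0$, let $H^P$ be the summand of $H(U'\cap\bigcap_{v\in P}U_1(v))$ on which the usual operator $\mathbf U_v$ has residual eigenvalue $\bar\alpha_v$ for each $v\in P$. The group $G\times\Delta_P$ acts on it. Put $M_\cD^P=(H^{P,+})_G$.

\begin{prop}\label{prop-TW}
\begin{enumerate}
\item $R_\cD^P$ acts on $M_\cD^P$, compatibly with $\Delta_P$, in such a way that the trace of $\Fr_v$ acts as $T_v$. The module $M_\cD^P\otimes E$ is cyclic and semisimple over $R_\cD^P\otimes E$.
\item $M_\cD^P$ is free over $\cO[\Delta_{P\setminus P_0}]$, with coinvariants $M_\cD^{P_0}$.
\item $M_{\cD,n}\simeq H_n(\Delta_{P_0},M_\cD^{P_0})$ as Hecke modules, for all $n\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
At the small level $U'$, the standard argument \cite[\S\S8.3, 8.4]{Fu} shows that $H^P$ is free over $\cO[\Delta_P]$, and that taking coinvariants under $\Delta_v$ removes $v$ from $P$. These identifications are $G$-equivariant. By Lemma \ref{lem-proj}, $H^P$ is projective over $\cO[G\times\Delta_{P\setminus P_0}]$. This proves (2). It also shows that both sides of (3) are equal to $H_n(G\times\Delta_{P_0},H^{P_0,+})$.

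By (2), $M_\cD^P$ is a lattice in a sum of lines indexed by distinct representations $\pi$. Each $\rho_\pi$ is a point of $R_\cD^P$, and this ring is topologically generated by traces of Frobenius elements \cite{Car4}. This gives (1). The compatibility with $\Delta_P$, for a suitable normalization of the diamond operators, is local-global compatibility at $P$.
\end{proof}

\section{Monodromy at a Steinberg place}\label{sec-mono}

Let $v$ be as in \S\ref{ss-iw}. Let $D'$ be the algebra obtained from $D$ by changing the invariants at $v$ and $\iota_0$. Consider the $G$-coinvariants of the module $H^{P_0}$ formed with three different structures at $v$:
\begin{itemize}
\item $H$, for $D$ with maximal level at $v$;
\item $H_0$, for $D$ with level $U_0(v)$;
\item $H'$, for $D'$ with maximal level at $v$, and with no condition on the sign.
\end{itemize}
All three are $\cO$-free, by Lemma \ref{lem-proj}.

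\subsection{Semistable reduction}

The following statement is due to Ribet \cite{Ri1} over $\Q$. For totally real fields, see Jarvis \cite{Ja} and Rajaei \cite{Raj}. It holds for any smooth type $\nu$ which is trivial at $v$.

\begin{prop}\label{prop-ss}
There are maps $f$ and $g$ as follows, commuting with the Hecke operators away from $v$, such that $\tau-1=f\circ g$.
\begin{enumerate}
\item If $D$ is indefinite, then $g:H_0\to H'$ is surjective, and $f:H'\to H_0$ is injective with saturated image.
\item If $D$ is definite, there is an exact sequence
$$0\longrightarrow H^{\oplus2}\longrightarrow H_0\overset f\longrightarrow H'\overset g\longrightarrow H_0\longrightarrow H^{\oplus2}\longrightarrow0.$$
Up to automorphisms of $H^{\oplus2}$, the outer maps are the pull-back and the trace for the two degeneracy maps.
\end{enumerate}
\end{prop}

\begin{proof}
We recall the derivation, working first at the small level. In each case the Shimura curve has a regular semistable model at $v$, to which $\cF$ extends. Let $Y$ be its geometric special fibre, $\tilde Y$ the normalization, and $V$ the sum of the stalks of $\cF$ at the nodes. Omitting the coefficients and Tate twists, we have exact sequences
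$$0\to H^0(Y)\to H^0(\tilde Y)\to V\to H^1(Y)\to H^1(\tilde Y)\to0,$$
$$0\to H^1(Y)\to H^1(X)\to V\to H^2(\tilde Y)\to H^2(X)\to0.$$
By the Picard--Lefschetz formula, $\tau-1$ is the composite $H^1(X)\to V\to H^1(X)$, up to a unit. The groups $H^0(Y)$ and $H^2(X)$ vanish at $\fm$.

In case (1), $\tilde Y$ consists of two copies of the smooth reduction at maximal level. The nodes are the supersingular points, and they form the Shimura set of $D'$ \cite{Car1}, \cite{Ja}. After localization, $H^0(\tilde Y)$ and $H^2(\tilde Y)$ vanish and $H^1(\tilde Y)$ is torsion-free.

In case (2), we use the \v{C}erednik--Drinfeld uniformization \cite{V}, \cite{Raj}. The components of $\tilde Y$ are projective lines, indexed by two copies of the Shimura set of $D$. The nodes form its Shimura set of level $U_0(v)$, and incidence is given by the degeneracy maps.

This proves both statements at the small level. All the modules in them are projective over $\cO[G]$, by Lemma \ref{lem-proj}. An injection of projective $\cO[G]$-modules with saturated image splits, and so does a bounded exact complex of projective modules. Both statements therefore pass to $G$-coinvariants.
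\end{proof}

\subsection{Removing a place}

\begin{prop}\label{prop-lower}
If $M_{\cD_v}^{P_0}$ is free of rank one over $R_{\cD_v}^{P_0}$, then $M_\cD^{P_0}$ is free of rank one over $R_\cD^{P_0}$. Moreover, $A$ is then isomorphic to a direct summand of $H_0$, and there is an exact sequence of $A$-modules
\begin{equation}\label{eq-node}
0\longrightarrow R_{\cD_v}^{P_0}\overset x\longrightarrow A\longrightarrow A/xA\longrightarrow0.
\end{equation}
\end{prop}

\begin{proof}
Write $M=M_\cD^{P_0}$ and $M'=M_{\cD_v}^{P_0}$. Let $H_{0,\bar\alpha}$ be the summand of $H_0$ on which $\mathbf U_v$ has residual eigenvalue $\bar\alpha$, and put $N=H_{0,\bar\alpha}^+$. Let $H'_{\bar\alpha}$ be the summand of $H'$ with sign $\bar\alpha$, so that $M'=(H'_{\bar\alpha})^+$.

Over $E$, the module $N$ is the sum of an old part and a new part. On the old part, $\mathbf U_v$ satisfies the characteristic polynomial of $\Fr_v$. On the new part, it is the eigenvalue of $\phi$ on the inertia invariants. So $A$ acts on $N$, with $\alpha$ acting as $\mathbf U_v$. On the old part $x$ is zero, and $a$ is invertible by genericity. On the new part $a$ is zero, and $x$ is invertible by local-global compatibility. The Iwahori invariants of each $\pi_v$ form a cyclic module over $\bar E[\mathbf U_v]$, so $N\otimes E$ is cyclic over $A\otimes E$.

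We claim that
\begin{equation}\label{eq-star}
N[a]=xN\simeq M'.
\end{equation}
The sign of a new form is determined by its Galois representation. Hence $f$ and $g$ respect the summands indexed by $\bar\alpha$. They are $A$-linear on them, since $A/aA$ is generated by traces.

Let $\rho$ be the universal representation over $A$. On whichever of $H_{0,\bar\alpha}$ and $H'_{\bar\alpha}$ comes from a curve, $A[G_F]$ acts through its quotient $\rho(A[G_F])=M_2(A)$. This can be checked over $E$. By Morita equivalence, that module is the tensor product of $\rho$ with its $+$ part.

Suppose that $D$ is indefinite. Then $H_{0,\bar\alpha}=\rho\otimes_AN$, and the image of $\tau-1$ is $\Lambda\otimes xN$. By Proposition \ref{prop-ss}(1), $xN$ is saturated in $N$ and isomorphic to $M'$. It has finite index in $N[a]$, which proves \eqref{eq-star}.

Suppose that $D$ is definite. Then $H'_{\bar\alpha}=\rho\otimes_AM'$, and $\tau-1$ has kernel $\Lambda\otimes M'$ and image $\Lambda\otimes xM'$. By Proposition \ref{prop-ss}(2), the kernel of $f$ on $N$ is $N[x]$, and $g(H'_{\bar\alpha})=N[a]$. These two submodules meet trivially, so
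$$\ker(\tau-1)=\ker g=f(N),\qquad\operatorname{im}(\tau-1)=f(N[a]).$$
Thus $f$ identifies $N/N[x]\simeq xN$ with $M'$, and $N[a]\subset xN+N[x]$. Since $xN\subset N[a]$ and $N[a]\cap N[x]=0$, we obtain \eqref{eq-star} again.

Lemma \ref{lem-node} now gives $N\simeq A$, $N[x]=aN\simeq A/xA$, and the sequence \eqref{eq-node}.

It remains to recover $M$. The degeneracy maps embed $M^{\oplus2}$ in $H_0^+$, with image $M+\mathbf U_vM$. By \eqref{eq-branches}, the part of this image belonging to $\bar\alpha$ is a submodule
$$N^{\mathrm{old}}\simeq M\otimes_{R_\cD^{P_0}}A/xA$$
of $N[x]$. The operator $\mathbf U_v$ is the product of the Atkin--Lehner operator $\Pi$, for which $\Pi^2=S_v$, and the operator $T_s$ of the finite simple reflection. Now $T_s+1$ is the trace to maximal level, so $T_s=-1$ modulo the image of the degeneracy maps. Consequently $\alpha^2=S_v$ on $N/N^{\mathrm{old}}$, and $a=q_v(\alpha^2-S_v)/\alpha$ kills this quotient. Therefore
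$$aN\subset N^{\mathrm{old}}\subset N[x]=aN.$$
So $M\otimes A/xA$ is free of rank one over $A/xA$. As $A/xA$ is faithfully flat over $R_\cD^{P_0}$, the proposition follows.
\end{proof}

\subsection{Adding places}

To add several places, we use congruences between Steinberg and supercuspidal types, as in \cite{Car3} and \cite{DT}.

\begin{prop}\label{prop-raise}
Suppose that $D$ is definite and $M_\cD^{P_0}\neq0$. Let $Q$ be a finite set of places outside $\Sigma\cup P_0$ at which {\bf st} is defined. Assume either that $\#Q\leq1$, or that $q_v\equiv-1\bmod\ell$ for all $v\in Q$. Then $M_{\cD_Q}^{P_0}\neq0$ for some choice of signs.
\end{prop}

\begin{proof}
First take one place $v$, and any smooth type $\nu$ which is trivial at $v$. If $H'=0$, then by Proposition \ref{prop-ss}(2) the composite $H^{\oplus2}\to H_0\to H^{\oplus2}$ is bijective. But its matrix has determinant $(1+q_v)^2-S_v^{-1}T_v^2\in\fm$, up to a unit. So $H\neq0$ implies $H'\neq0$.

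Now let $Q=Q_1\cup\{v\}$, and assume the result for $Q_1$. For $u\in Q_1$, choose a character $\theta_u$ of $\F_{q_u^2}^\times/\F_{q_u}^\times$ of order $\ell$. View it as a character of the units of the division algebra at $u$. Twisting $\nu$ by $\prod\theta_u$ does not change our modules modulo $\varpi$. They are $\cO$-free by Lemma \ref{lem-proj}, so the twist does not affect whether they vanish.

Hence there is a form which contains $\theta_u$ at each $u\in Q_1$, and is of the given type elsewhere. Under the Jacquet--Langlands correspondence, containing $\theta_u$ is equivalent to containing the associated cuspidal representation of $\GL_2(k(u))$. Apply the first paragraph on $D$, with these cuspidal representations included in $\nu$. We obtain a form which is also Steinberg at $v$. Transfer it to the algebra of $\cD_Q$, and remove the twist by $\prod\theta_u$.
\end{proof}

\section{Chebotarev density argument}\label{sec-cheb}

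Let $L/F$ be the extension cut out by $\ad$ and $\omega$, and put $L_n=L(\zeta_{\ell^n})$. We distinguish three cases. In each of them we specify which finite sets of places outside $\Sigma\cup P_0$ are called \emph{auxiliary}.
\begin{itemize}
\item[(I)] (TW) holds. Then $H^1(L/F,\ad(1))=0$ by \cite[\S9.1]{Fu}. Only the empty set is auxiliary.
\item[(II)] $\ell=5$, and $\Gal(L/F)\simeq\PGL_2(\F_5)$ is the projective image. An auxiliary set has at most one element, whose Frobenius has order $5$ in this group.
\item[(III)] The dihedral case. An auxiliary set consists of places $v$ with $q_v\equiv-1\bmod\ell$ and $\tr\rb(\Fr_v)=0$.
\end{itemize}
Every auxiliary set satisfies the assumptions on $Q$ in Proposition \ref{prop-raise}.

\begin{dfn}
A type $\cD$ is \emph{patchable} if there is an $r\geq1$ with the following property. For every $n$ there is a set $P$ of $r$ Taylor--Wiles places outside $P_0$, with $q_v\equiv1\bmod\ell^n$, such that $H^{1,\perp}_{\cD,P\cup P_0}=0$.
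\end{dfn}

\begin{lem}\label{lem-patchable}
Suppose that $H^{1,\perp}_{\cD,\emptyset}$ meets $H^1(L/F,\ad(1))$ trivially in cases {\rm(I)} and {\rm(II)}, or meets $H^1(F,W(1))$ trivially in case {\rm(III)}. Then $\cD$ is patchable.
\end{lem}

\begin{proof}
Fix $n$ and a non-zero class $\varphi\in H^{1,\perp}_{\cD,P_0}$. Let $V$ be the $k$-span of $\varphi(G_{L_n})$, which is stable under $G_F$. It suffices to find $g\in G_{F(\zeta_{\ell^n})}$ such that $\rb(g)$ has distinct eigenvalues and $V\not\subset(g-1)\ad$. Indeed, we then have $\varphi(hg)\notin(g-1)\ad$ for some $h\in G_{L_n}$. So the Chebotarev theorem gives a Taylor--Wiles place of level $n$ at which $\varphi$ is non-zero.

In cases (I) and (II), $\Gal(L_n/L)$ is central in $\Gal(L_n/F)$, and $H^0(F,\ad(1))=0$. Hence $H^1(L_n/F,\ad(1))=H^1(L/F,\ad(1))$, and $V\neq0$. The restriction of $\rb$ to $F(\zeta_{\ell^n})$ is absolutely irreducible \cite[\S9.1]{Fu}, so its image has an element with distinct eigenvalues. If $V=\ad$, any such element works. Otherwise the projective image is dihedral, of order prime to $\ell$. Take $0\neq u\in V$, and choose $g\in G_{F(\zeta_{\ell^n})}$ with $\tr(\rb(g)u)\neq0$. Then $\rb(g)$ is semisimple and non-scalar, and $u\notin(g-1)\ad$.

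In case (III), the component of $\varphi$ in $H^1(F,\fc(1))$ is non-zero. Suppose that it became zero over $L_n$. As $[L:F]$ is prime to $\ell$, the module $\fc(1)$ would be trivial, so $\rb$ would be exceptional. The component would then cut out the subextension of degree $\ell$ of $K(\zeta_{\ell w})/F$. It would be non-zero at $y$, whereas $\varphi$ vanishes at $y$. So $V\not\subset W$. Choose $g\in G_{F(\zeta_{\ell^n})}$ with $\psi(g)\neq\psi'(g)$. Then $(g-1)\ad=W$.
\end{proof}

\begin{prop}\label{prop-cheb}
Every auxiliary set is contained in an auxiliary set $Q$ such that $\cD_Q$ is patchable for every choice of signs.
\end{prop}

\begin{proof}
We verify the assumption of Lemma \ref{lem-patchable} for $\cD_Q$. In case (I) there is nothing to prove.

In case (II), take $Q=\{v\}$. The element $\Fr_v$ generates a Sylow $5$-subgroup of $\Gal(L/F)$. So every non-zero class in $H^1(L/F,\ad(1))$ restricts to a non-zero unramified class at $v$. On the other hand, $H^1(F_v,\ad)$ has dimension two, and is the sum of $L_v$ and the unramified line. Hence $L_v^\perp$ contains no non-zero unramified class.

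In case (III), project the local conditions of $\cD_Q$ to $W$ by means of \eqref{eq-dec}. Let $\cS_Q\subset H^1(F,W)$ and $\cS_Q^\perp\subset H^1(F,W(1))$ be the resulting Selmer group and its dual. Then
$$\cS_Q^\perp=H^{1,\perp}_{\cD_Q,\emptyset}\cap H^1(F,W(1)),$$
and we must make this group vanish. We use two remarks. Restriction to $L$ is injective on $H^1$, since $[L:F]$ is prime to $\ell$. Also, given two non-zero homomorphisms $G_L\to k$, we can avoid a prescribed value of each at the same element, since their kernels have index at least $3$.

\medskip
\emph{The field $K$ is totally real.} An auxiliary place $v$ splits in $K$, and $W=\fn\oplus\fn^-$ is the sum of the two root lines of $\fc$. Frobenius acts by $-1$ on $W$, so $H^1_\ur(F_v,W)=0$. It acts trivially on $W(1)$, and $H^1(F_v,W(1))=H^1_\ur(F_v,W(1))\simeq W$. Adding $v$ replaces this space by one of the two root lines, depending on the sign. In particular $\cS_Q^\perp\subset\cS_\emptyset^\perp$.

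Let $0\neq\varphi\in\cS_\emptyset^\perp$. The span of $\varphi(G_L)$ is $G_F$-stable, so it lies in neither root line. Choose $h\in G_L$ such that both components of $\varphi(hc)$ are non-zero. A place with Frobenius close to $hc$ is auxiliary, and it excludes $\varphi$ for either sign. We add one such place for each of the finitely many $\varphi$.

\medskip
\emph{The field $K$ is CM.} At each real place $h^0(F_v,W)=1$, and $H^0(F,W(1))=0$. Apply the Greenberg--Wiles formula, together with \eqref{eq-loc} and Lemma \ref{lem-trans}. It shows that $\dim\cS_Q-\dim\cS_Q^\perp\geq0$.

An element $g$ with $\omega(g)=-1$ lies outside $G_K$, so $\tr\rb(g)=0$. Write $W=W_g^+\oplus W_g^-$ for its eigenlines. Let $v$ be a new place with Frobenius close to $hg$, where $h\in G_L$. It is auxiliary, and we have decompositions into lines
\begin{align*}
H^1(F_v,W)&=H^1(F_v,W_g^+)\oplus H^1(F_v,W_g^-),\\
H^1(F_v,W(1))&=H^1(F_v,W_g^+(1))\oplus H^1(F_v,W_g^-(1)).
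\end{align*}
The unramified lines are those of $W_g^+$ and $W_g^-(1)$. The two root lines of $\rb(g)$ are the isotropic lines in $\fc\oplus W_g^-$, so both project isomorphically to $W_g^-$. Hence the conditions imposed by {\bf st} are the lines of $W_g^-$ and $W_g^+(1)$, for either sign. It follows that $\cS_Q$ and $\cS_Q^\perp$ do not depend on the signs, and that the difference of their dimensions does not depend on $Q$.

By global reciprocity, we have the following two implications.
\begin{itemize}
\item[(a)] If some class of $\cS_Q$ is non-zero at $v$, then $\cS^\perp_{Q\cup\{v\}}$ consists of the classes of $\cS_Q^\perp$ which vanish at $v$.
\item[(b)] If some class of $\cS_Q^\perp$ is non-zero at $v$, then $\cS_{Q\cup\{v\}}$ consists of the classes of $\cS_Q$ which vanish at $v$.
\end{itemize}

Among the auxiliary sets containing the given one, choose $Q$ with $\dim\cS_Q^\perp$ minimal. Suppose that this dimension is positive. Then $\cS_Q\neq0$ as well. By (a) and minimality, the following cannot happen:
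\begin{itemize}
\item[($*$)] for some $g$ with $\omega(g)=-1$, there are $s\in\cS_Q$ and $\varphi\in\cS_Q^\perp$ such that $s(G_L)\not\subset W_g^-$ and $\varphi(G_L)\not\subset W_g^+$.
\end{itemize}
Indeed, we could then choose $h$ so that both classes are non-zero at $v$.

If $W$ is irreducible, then ($*$) holds for $g=c$. So $W=W_1\oplus W_2$ is a sum of two quadratic characters, both non-trivial on $G_{F(\zeta_\ell)}$. Choose $g_1$ and $g_2$ with $\omega(g_i)=-1$ and $W_{g_i}^+=W_i$. Since ($*$) fails for both of them, after renumbering we have
$$\cS_Q\subset H^1(F,W_1),\qquad\cS_Q^\perp\subset H^1(F,W_1(1)).$$
Using $g_2$, choose $v$ at which some class of $\cS_Q^\perp$ is non-zero. All classes of $\cS_Q$ vanish at $v$. By (b) we get $\cS_{Q\cup\{v\}}=\cS_Q$, so $Q\cup\{v\}$ is also minimal. By dimension, $\cS^\perp_{Q\cup\{v\}}$ contains a class which is non-zero at $v$. This class has a non-zero component in $H^1(F,W_2(1))$. Then ($*$) holds for $Q\cup\{v\}$ and $g_1$, which is a contradiction.
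\end{proof}

\section{The main theorem}\label{sec-main}

Call an auxiliary set $Q$, with a choice of signs, \emph{resolving} if $\cD_Q$ is patchable and $M_{\cD_Q}^{P_0}\neq0$.

\begin{lem}\label{lem-res}
Let $Q$ be resolving. Then for every $Q_1\subset Q$, the module $M_{\cD_{Q_1}}^{P_0}$ is free of rank one over $R_{\cD_{Q_1}}^{P_0}$. Moreover, the image of $\delta$ in $R_{\cD_Q}^{P_0}$ lies in $\cO$.
\end{lem}

\begin{proof}
Take sets $P$ as in the definition of patchability for $\cD_Q$. Since $\#P_0=h^0(F,\ad(1))$, formula \eqref{eq-GW} shows that $R_{\cD_Q}^{P\cup P_0}$ has $r$ generators. Propositions \ref{prop-patch} and \ref{prop-TW} give both assertions for $Q_1=Q$. We then apply Proposition \ref{prop-lower} at each place of $Q\setminus Q_1$ in turn.
\end{proof}

\begin{prop}\label{prop-exist}
If $M_\cD^{P_0}\neq0$, then a resolving set exists. If $D$ is definite, it can be chosen to contain any given auxiliary set.
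\end{prop}

\begin{proof}
For definite $D$, combine Propositions \ref{prop-cheb} and \ref{prop-raise}.

For indefinite $D$, take $Q$ as in Proposition \ref{prop-cheb}. We may assume that $Q\neq\emptyset$. Choose a totally real quadratic extension $F'/F$ which splits at $\Sigma$ and ramifies at $Q\cup P_0$. It is linearly disjoint from $L$, so $\rb|_{G_{F'}}$ falls under the same case as $\rb$. The places above $Q$ form an auxiliary set $Q'$. The places above $P_0$ form a set $P_0'$ as in \S\ref{ss-global}.

Let $\cD'$ be the type over $F'$ with the same local conditions above $\Sigma$. Its quaternion algebra is definite, by parity. By base change \cite{L}, $M_{\cD'}^{P_0'}\neq0$. By the definite case and Lemma \ref{lem-res}, there is a choice of signs at $Q'$ for which $R'=R_{\cD'_{Q'}}^{P_0'}$ is isomorphic to its Hecke module. Thus $R'$ is finite over $\cO$, and all its $\bar E$-points are modular. Use the same signs at $Q$.

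Restriction defines a map $R'\to R_{\cD_Q}^{P_0}$. It is surjective, because $H^1(F,\ad)\to H^1(F',\ad)$ is injective. So $R_{\cD_Q}^{P_0}$ is finite over $\cO$. By Lemma \ref{lem-pres} it has dimension at least one, and hence it has an $\bar E$-point $\rho$.

The restriction $\rho|_{G_{F'}}$ comes from a representation $\pi'$ occurring in the Hecke module of $R'$. By cyclic descent \cite{L}, $\rho=\rho_\pi$ for some $\pi$. At $\Sigma$, the components of $\pi$ are those of $\pi'$. At $Q$ the monodromy of $\rho$ is non-zero, so $\pi_v$ is an unramified twist of the Steinberg representation, with the chosen sign. At the remaining places $\pi_v$ has the required fixed vectors, by local-global compatibility. Thus $\pi$ contributes to $M_{\cD_Q}^{P_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Proposition \ref{prop-TW}(3), $M_\cD=M_\cD^{P_0}/(\delta-1)$. Hence $M_\cD^{P_0}\neq0$. Proposition \ref{prop-exist} and Lemma \ref{lem-res} give
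\begin{equation}\label{eq-free}
M_\cD^{P_0}\simeq R_\cD^{P_0}.
\end{equation}
This ring is therefore finite flat over $\cO$ and reduced. It is a complete intersection by Lemma \ref{lem-pres}. Dividing \eqref{eq-free} by $\delta-1$ gives $M_\cD\simeq R_\cD$. The image of $R_\cD$ in $\operatorname{End}(M_\cD\otimes E)$ is thus $R_\cD$ modulo torsion. If $\rb$ is not exceptional, then $P_0=\emptyset$, and the last assertion follows.
\end{proof}

\section{The exceptional case}\label{sec-exc}

Suppose that $\rb$ is exceptional and $M_\cD\neq0$. Write $B=R_\cD^{P_0}$ and $\Delta=\Delta_y$, and put $\Nm=1+\delta+\dots+\delta^{w-1}$. Then $R_\cD=B/(\delta-1)$.

\subsection{Tate homology}

\begin{proof}[Proof of Theorem \ref{thmB}]
The Tate homology of $\Delta$ with coefficients in $B$ is given, in even and odd degrees respectively, by
$$C_0=B[\Nm]/(\delta-1)B,\qquad C_1=B[\delta-1]/\Nm B.$$
Since $B$ is a finite flat Gorenstein $\cO$-algebra,
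$$B[\delta-1]=\Hom_B(R_\cD,B)\simeq\Hom_\cO(R_\cD,\cO).$$
Multiplication by $\Nm$ therefore gives the exact sequence of the theorem. Assertion (2) follows from \eqref{eq-free} and Proposition \ref{prop-TW}(3).

We prove (1). Let $Q$ be a resolving set, and put $B_Q=R_{\cD_Q}^{P_0}$. Every $v\in Q$ has $q_v\equiv-1\bmod\ell$, so $U_0(v)=U_1(v)$. Apply Lemma \ref{lem-proj} with level $U_0(v)$ at $v$ and $U_0(y)$ at $y$. It shows that the module $H_0$ of \S\ref{sec-mono} is free over $\cO[\Delta]$. Hence, at each step from $\cD_Q$ to $\cD$, the middle term of \eqref{eq-node} is free over $\cO[\Delta]$. The connecting maps give Hecke-equivariant isomorphisms
$$\widehat H_n(\Delta,B)\simeq\widehat H_{n-\#Q}(\Delta,B_Q).$$

By Lemma \ref{lem-res}, $\delta$ acts on the free $\cO$-module $B_Q$ by a root of unity $\zeta\in\cO$. If $\zeta=1$, its Tate homology is $B_Q/w$ in odd degrees and zero in even degrees. If $\zeta\neq1$, it is $B_Q/(\zeta-1)$ in even degrees and zero in odd degrees, and $\zeta-1$ divides $w$. In either case one of $C_0$, $C_1$ vanishes, and the other is isomorphic to
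$$C=B_Q/(\delta-1,w)=R_{\cD_Q}/w.$$

To identify $C$ with $C_\cD$, regard both as quotients of the unrestricted deformation ring with ramification in $\Sigma\cup Q\cup P_0$. As a module, $C$ is a subquotient of $B$ killed by $\delta-1$ and $w$. So it is a quotient ring of $R_\cD/w$.

For almost every place $u$ inert in $K$, the operator $T_u$ on $M_\cD^{P_0}$ factors through level $U_0(u)$. There the Hecke module is again free over $\cO[\Delta]$, so $T_u$ kills Tate homology. By the Chebotarev theorem, $C$ is a quotient of $C_\cD$.

Conversely, consider the universal representation over $C_\cD$ at a place $v\in Q$. It is unramified, and $\Fr_v$ has trace zero. Since $\Fr_v$ acts on $K$ as complex conjugation, $q_v\equiv-1\bmod w$. So the eigenvalues of $\Fr_v$ are $\alpha$ and $-\alpha=q_v\alpha$, and the representation is of type $\cD_Q$. Hence $C_\cD$ is a quotient of $C$, which proves (1).

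For (3), note that in parallel weight two the local system on the orbifold is given by a character of order prime to $\ell$. If $j=0$, its $H_0$ is torsion-free, so $C_0=0$. If $j=1$, its $H_4$ is the sum of the groups $H_4$ of the stabilizers of the elliptic points. These stabilizers are cyclic, so the groups vanish. Hence $C_1\simeq M_{\cD,3}=0$.
\end{proof}

\begin{rem}\label{rem-example}
A weight two newform of level $13$ has a mod $3$ representation which is irreducible and induced from $\Q(\sqrt{-3})$. This is Serre's example \cite{Ri2}. Restrict it to a cyclic totally real field $F\neq\Q$ in which $3$ and $13$ are unramified. Let $\cD$ have parallel weight two, with conditions {\bf fl} above $3$ and {\bf f} above $13$.

The base change of the newform has a type congruent to $\nu$ modulo $\varpi$, so $M_\cD\neq0$. The algebra $D$ splits at all finite places. By Theorem \ref{thmB}, the map $R_\cD\to T_\cD$ is an isomorphism if and only if $[F:\Q]$ is even.
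\end{rem}

\begin{rem}
The proof shows that $\bigoplus_nM_{\cD,n}$ is free of rank one over the graded ring $\Tor_*^{\cO[\Delta]}(B,\cO)$. Galatius and Venkatesh \cite{GV} describe the removal of a Taylor--Wiles place from a derived deformation ring by such a derived tensor product. Theorem \ref{thmB} can thus be read as an analogue of their freeness theorem, in which the derived structure comes from roots of unity rather than from infinite places. We do not use or prove a comparison with their simplicial rings.
\end{rem}

\subsection{Selmer groups}\label{ss-selmer}

Let $\fp$ be the kernel of the map $R_\cD\to\cO$ defined by $\rho$. The Selmer group in Corollary \ref{corC} is $\Hom(\fp/\fp^2,E/\cO)$. It is finite, since $R_\cD\otimes E$ is reduced.

Put $S=(H(U')^+)^G$. The norm of $G$ defines a map $M_\cD\to S$, which is bijective over $E$. Let $M_\rho$ be the torsion-free quotient of $M_\cD/\fp M_\cD$. The inverse of the norm, followed by projection, maps the line $S[\fp]$ onto $\eta_\rho M_\rho$ for a fractional ideal $\eta_\rho$. This defines the congruence ideal. The definitions make sense whether or not $\rb$ is exceptional.

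\begin{proof}[Proof of Corollary \ref{corC}]
For a finite flat complete intersection with an augmentation, the cotangent module and the congruence module have the same length \cite{Len}. If $\rb$ is not exceptional, the norm is an isomorphism and the term $H^0$ vanishes, so this is the assertion.

Suppose that $\rb$ is exceptional. As in Proposition \ref{prop-TW}, the map $M_\cD\to S$ is identified with $\Nm:B/(\delta-1)\to B[\delta-1]$. So the congruence ideal of $B$ at $\rho$ is $w\eta_\rho$. Let $\Sel$ be our Selmer group, and $\Sel^y$ the one with no condition at $y$. Since $B$ is a complete intersection,
\begin{equation}\label{eq-sel}
\length\Sel^y=\ord\eta_\rho+\ord w.
\end{equation}

Put $\mathsf T=\ad^0\rho$ and $\mathsf A=\mathsf T\otimes E/\cO$. Let $X^y\subset X\subset H^1(F,\mathsf T(1))$ be the dual Selmer groups of $\Sel^y$ and $\Sel$. Poitou--Tate duality gives an exact sequence
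$$0\to\Sel\to\Sel^y\to H^1(F_y,\mathsf A)/H^1_\ur(F_y,\mathsf A)\to\Hom(X/X^y,E/\cO)\to0.$$
The local term has length $\ord w$.

Since $\Sel$ is finite, so is $X$, by the Greenberg--Wiles formula. The local conditions for $\mathsf A$ are divisible, because the local lifting rings are smooth. Their annihilators therefore contain all torsion classes. Hence
$$X=H^1(F,\mathsf T(1))_{\mathrm{tors}}=H^0(F,\mathsf A(1)).$$
This group injects into $H^0(F_y,\mathsf A(1))=H^1(F_y,\mathsf T(1))_{\mathrm{tors}}$, so $X^y=0$. Comparing lengths with \eqref{eq-sel} gives the corollary.
\end{proof}

\end{document}
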